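\documentclass{amsproc}
\usepackage{amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\l{\lambda}\def\t{\theta}\def\z{\zeta}\def\d{\delta}\def\k{\kappa}
\def\g{\gamma}\def\o{\omega}\def\O{\Omega}\def\s{\sigma}\def\vt{\vartheta}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\P{{\mathbb P}}\def\E{{\mathbb E}}
\def\cC{{\mathcal C}}\def\cS{{\mathcal S}}\def\cB{{\mathcal B}}\def\cD{{\mathcal D}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}

\title[Interlaced particles and the Gaussian free field]{Interlaced particles on the circle, the five-vertex model and the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a family of Markov chains of interlaced particles on the discrete circle which contains both a reflected system and a conditioned, determinantal one. The stationary trajectories of these chains are Gibbs measures for the five-vertex model on the infinite cylinder. We prove that the height function converges to a Gaussian free field, and we compute its complex structure and its coupling constant, which varies with the density and the current. For attractive interactions of any strength the result holds throughout the liquid phase. In particular, it applies to the reflected system as soon as this is tilted towards a higher current, by however small an amount.
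\end{abstract}

\maketitle

\section{Introduction}

On the line, systems of reflected particles can be read off from systems of particles conditioned never to collide, and so they inherit a determinantal structure. Metcalfe, O'Connell and Warren~\cite{mow} began the study of the corresponding objects on the circle. They coupled interlaced copies of the conditioned processes using a periodic Skorohod reflection, and showed that the trajectories of an interlacing chain form a determinantal point process on the infinite cylinder. No such description is known for reflected particles on the circle, whose fluctuations are of Kardar-Parisi-Zhang type~\cite{bl1,bl2}. In this paper we study a family of chains which joins the two kinds of system. We show that the Gaussian free field, familiar from the determinantal case, persists all the way to the reflected system, where its variance diverges.

We first describe the chains. Fix $0<n<N$ and consider strictly increasing integer sequences $x=(x_j,\ j\in\Z)$ with $x_{j+n}=x_j+N$. Forgetting the labels gives an element of $C_n^N$, the set of configurations of $n$ particles on a circle with $N$ sites. Put $|x|=x_1+\cdots+x_n$, and write $x\preceq y$ if $x_j<y_j\le x_{j+1}$ for all $j$. For $\k>0$, let
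$$T(x,y)=\k^{\#\{1\le j\le n:\ y_j=x_{j+1}\}}\,1_{x\preceq y},\qquad p=1-1/\k .$$
For $q>0$, the kernel $T(x,y)q^{|y|-|x|}$ induces an irreducible matrix on $C_n^N$. With $\Lambda_0$ and $\psi$ its Perron-Frobenius eigenvalue and right eigenvector, define
\begin{equation}\label{P}
P(x,y)=\frac{\psi(y)}{\Lambda_0\psi(x)}\,T(x,y)\,q^{|y|-|x|}.
\end{equation}
Let $(x(t),\ t\in\Z)$ be a chain with this kernel whose image in $C_n^N$ is stationary. Its {\em height function}, of which only differences will matter, is
$$h(a,t)=\max\{j:\ x_j(t)\le a\},\qquad a,t\in\Z .$$

If $\k=1$, then $\psi$ is the Vandermonde function of non-colliding walks on the circle, and for $q=1$ we recover the discrete interlacing chain of~\cite{mow}. If $\k>1$ and $q=p$, then $\psi$ is constant. Each particle now attempts an independent geometric jump and is blocked at the previous position of its neighbour. This is the reflected system. For $q>p$, the chain arises from weighting long trajectories of the reflected system by $q/p$ to the power of the total displacement. In general, joining $x_{j+1}(t)$ to $x_j(t+1)$ produces non-touching lattice paths with a weight $\k^{-1/2}$ for each corner. This is the five-vertex model~\cite{nk,dkw}, which is attractive for $\k>1$ and repulsive for $\k<1$.

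To state our results we need a change of variables. Fix $\rho\in(0,1)$ and put $r_c=|p|\rho^\rho(1-\rho)^{1-\rho}$. The function $F(\z)=\z(1-p/\z)^\rho$ maps the exterior of the lemniscate $\{|F|=r_c\}$ conformally onto the exterior of the disc of radius $r_c$. For $r>r_c$, set
$$\z(\t)=F^{-1}(re^{i\t}),\qquad \o=\z(\pi\rho).$$
Let $\vt_0,\vt_p,\vt_1\in(0,\pi)$ be the arguments of $\o$, $\o-p$ and $\o-1$, and let $\phi=\pi+\vt_0-\vt_p$. Since $\arg F(\o)=\pi\rho$, we have $\vt_0=\rho\phi$. The equation
\begin{equation}\label{q}
\log q=\frac1{2\pi\rho}\int_{-\pi\rho}^{\pi\rho}\log|\z(\t)|\,d\t
\end{equation}
has $d\log q/d\log r=\phi/\pi>0$, so it is a bijection between $r>r_c$ and $q>q_c$, for some $q_c$. If $\k\ge1$ then $q_c=p$. Indeed, for $p>0$ and $r=r_c$ the right side of (\ref{q}) is the average of $\log|\z|$ over the lobe containing $p$, with respect to harmonic measure from $p$. Define
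$$\g=\frac\phi\pi,\qquad K=\g^{-2},\qquad \s=\frac{\pi-\vt_1}{\phi},\qquad
\O=\frac1{\o-(1-\rho)p}\left(\frac{\o(\o-p)}{\o-1}-\s p\right)-1 .$$
We will see that $\Im\O<0$. Thus
$$G(a,t)=-\frac K{2\pi^2}\log\bigl|2\sin\pi(a+\O t)\bigr|$$
is the covariance of a Gaussian free field on the cylinder $(\R/\Z)\times\R$, defined modulo constants, with complex coordinate $a+\O t$.

\begin{thm}\label{gff}
Let $\k>0$, $\rho\in(0,1)$, $q>q_c$ and $n=\lfloor\rho N\rfloor$. Let $\varphi$ be a bounded, measurable, compactly supported function on $[0,1)\times\R$ with integral zero, and put
$$X_N=\iint\varphi(a,t)\,h(\lfloor Na\rfloor,\lfloor Nt\rfloor)\,da\,dt .$$
As $N\to\infty$, $X_N-\E X_N$ converges in law, with all moments, to a centred Gaussian variable with variance $\iint\varphi(u)\varphi(u')G(u-u')\,du\,du'$.
\end{thm}

\begin{thm}\label{var}
In the same setting, fix $\epsilon>0$. Uniformly in $a\in\Z$ and $\epsilon N\le t\le N/\epsilon$, the difference $h(a,t)-h(0,0)$ has variance $\pi^{-2}K\log N+O(1)$ and is asymptotically normal.
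\end{thm}

For $\k\ge1$ the point $\o$ ranges over the whole upper half-plane, which is the liquid phase of~\cite{dkw}. For $\k>1$ we have $K>1$, and $K\to\infty$ as $q\downarrow p$. At $q=p$ the kernel is doubly stochastic and the heights fluctuate on the scale $\sqrt N$, so the condition $q>p$ cannot be relaxed to $q\ge p$.

Gaussian behaviour with a varying coupling constant was predicted for the five-vertex model by Noh and Kim~\cite{nk}, and for exclusion processes at high current by Spohn~\cite{spohn} and Karevski and Sch\"utz~\cite{ks}. Limit shapes were found by de Gier, Kenyon and Watson~\cite{dkw}, and the angle $\phi$ appears in the Hessian of the surface tension~\cite{kp}. For determinantal models, convergence to the free field goes back to Kenyon~\cite{kenyon}; see~\cite{huang} for a recent account. Beyond these it is known for small perturbations of dimer models~\cite{gmt} and for the six-vertex model at zero slope with $-1\le\Delta\le-1/2$~\cite{dklm}. As far as we know, there is no earlier result of this kind for the five-vertex model away from a small neighbourhood of $\k=1$.

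The proof uses a formula for the joint law of the heights, obtained in Section 2 by the method which Baik and Liu~\cite{bl2} developed for the periodic exclusion process. It is a sum over Bethe states of products of Cauchy determinants. In Section 3 we show that only states of low energy contribute. In Section 4 we compare the determinants for these states with those of the case $\k=1$, and bound their sum. In Section 5, Poisson summation reduces the moments to a computation with free bosons. Extracting critical behaviour from low-lying states is a familiar idea in the physics literature~\cite{kkmst}. The main work here is to control all the other terms, uniformly down to short distances.

\section{Eigenfunctions and the law of the heights}

Put $v(\z)=1-p/\z$ and $Q(\z)=v(\z)^n\z^N=\z^{N-n}(\z-p)^n$. Suppose that $z\ne0$ and that the equation $Q=z$ has simple roots. For a set $W=\{\z_1,\ldots,\z_n\}$ of $n$ roots, with complement $W^c$ among the roots, write $v_i=v(\z_i)$ and
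$$R_W(x)=\det\bigl(v_i^{\,j}\z_i^{x_j}\bigr)_{1\le i,j\le n},\qquad
L_W(x)=\det\bigl(v_i^{-j}\z_i^{-x_j-1}\bigr)_{1\le i,j\le n},$$
$$\Pi=\prod_i\z_i,\qquad \tau=(-1)^{n-1}z\prod_i v_i^{-1},\qquad
\Lambda=\k^n\,\Pi\prod_{\z\in W^c}(1-\z).$$
The translation $x_j\mapsto x_j+1$ multiplies $R_W$ by $\Pi$, and the relabelling $x_j\mapsto x_{j+1}$ multiplies it by $\tau$. They multiply $L_W$ by the reciprocals. The next three lemmas are known in substance; see~\cite{gs}, \cite{bl1} and~\cite{ms,bl2}, respectively. We include proofs in our notation.

\begin{lem}\label{eig}
$TR_W=\Lambda R_W$ and $L_WT=\Lambda L_W$.
\end{lem}
\begin{proof}
Let $c_j=(v_i^j\z_i^{x_j})_i$, so that $c_{j+n}=zc_j$. We have
$$\sum_{x_j<y\le x_{j+1}}\k^{1_{y=x_{j+1}}}\z^y=\frac\z{1-\z}\bigl(\z^{x_j}-\k v(\z)\z^{x_{j+1}}\bigr).$$
Hence $TR_W$ is $\prod_i\z_i/(1-\z_i)$ times the determinant with columns $c_j-\k c_{j+1}$, which is $(1-\k^nz)R_W$. Finally, $1-\k^nz=\k^n(Q(1)-z)$ is $\k^n$ times the product of $1-\z$ over all roots. If $1$ is a root, use continuity. The proof for $L_W$ is the same, with $j-1$ in place of $j+1$.
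\end{proof}

\begin{lem}\label{complete}
On any circle centred at zero which avoids the critical values of $Q$,
$$\oint\frac{dz}{2\pi iz}\sum_WR_W(x)L_W(y)\prod_{\z\in W}\frac{Q(\z)}{Q'(\z)}=1_{x=y}.$$
\end{lem}
\begin{proof}
By the Cauchy-Binet formula, the sum is the determinant whose $(i,j)$ entry is the sum, over the roots, of the residues of $v^{i-j}\z^{x_i-y_j-1}Q/(Q-z)$. For large $z$ the roots lie between two circles. Expanding in $z/Q$ on the outer circle and in $Q/z$ on the inner one shows that this entry is $\sum_{k\in\Z}z^{-k}f(i+kn,j)$, where
$$f(i,j)=\binom{i-j}{x_i-y_j}(-p)^{x_i-y_j}\,1_{x_i\ge y_j}.$$
This sum is finite, so the expression holds for all $z$. The integral is therefore $\sum_w\operatorname{sgn}(w)\prod_{j=1}^nf(w(j),j)$, taken over bijections $w$ of $\Z$ with $w(j+n)=w(j)+n$ and $\sum_{j=1}^n(w(j)-j)=0$. The identity contributes $1_{x=y}$.

For any other $w$ there is a $j$ with $w(j)>j$. The net flux of $w$ across $j+\frac12$ is zero, so there is also a $j'>j$ with $w(j')\le j$. The sequences $\bar x_i=x_i-i$ and $\bar y_i=y_i-i$ are non-decreasing. If $f(w(j),j)$ and $f(w(j'),j')$ were both non-zero, we would have
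$\bar x_{w(j')}\le\bar x_{w(j)}\le\bar y_j\le\bar y_{j'}<\bar x_{w(j')}$, which is absurd.
\end{proof}

\begin{lem}\label{cauchy}
Let $W,W'$ correspond to $z\neq z'$. Then
$$\sum_{1\le x_1<\cdots<x_n\le N}R_W(x)L_{W'}(x)=\Bigl(\frac z{z'}-1\Bigr)^{n-1}\Bigl(\frac\tau{\tau'}-1\Bigr)\prod_i\frac{\z_i-p}{\z_i'-p}\,\det\Bigl(\frac1{\z_i-\z'_k}\Bigr).$$
\end{lem}
\begin{proof}
Regard matrices as elements of degree one in the commutative algebra $\bigoplus_k\bigwedge^k\C^n\otimes\bigwedge^k\C^n$, in which $B^n/n!=\det B$. Introduce the vectors $e_{j,b}=(v_i^j\z_i^b)_i$ and $e'_{j,b}=((v'_k)^{-j}(\z'_k)^{-b-1})_k$, and the matrices
$$A_{j,b}=\Bigl(\frac{(v_i/v'_k)^j(\z_i/\z'_k)^b}{\z_i-\z'_k}\Bigr)_{i,k},\qquad B_{j,b}=A_{j,b+1}-A_{1,1}.$$
Direct calculation gives
$$B_{j,b}=B_{j,b-1}+e_{j,b}\otimes e'_{j,b}=B_{j-1,b-1}+e_{j-1,b}\otimes e'_{j,b}.$$
Since $e'_{j,b}\wedge e'_{j,b}=0$, the elements $S_{j,b}=B_{j,b}^j/j!$ satisfy
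$$S_{j,b}=S_{j,b-1}+S_{j-1,b-1}\,(e_{j,b}\otimes e'_{j,b}).$$
Also $S_{j,j-1}=0$, because $B_{j,j-1}$ has rank less than $j$. Thus $S_{j,b}$ is the sum of $\prod_{i\le j}e_{i,x_i}\otimes e'_{i,x_i}$ over $1\le x_1<\cdots<x_j\le b$, and the sum in the lemma is $\det B_{n,N}$. The entries of $B_{n,N}$ are
$$\frac{z/z'-1}{\z_i-\z'_k}+\frac{z/z'}{\z'_k}-\frac1{\z'_k-p}.$$
The determinant is an affine function of the vector added to each row. Adding $(1/(\z'_k-c))_k$ to each row of the Cauchy matrix multiplies its determinant by $\prod_i(\z_i-c)/(\z'_i-c)$. Using this with $c=0$ and $c=p$ gives the result.
\end{proof}

From now on we write $\rho$ for $n/N$, so that $Q=F^N$. For $r>r_c$ and $z=(-1)^{n-1}r^Ne^{2\pi i\d}$, the roots are the points $\z(\t)$ with
$$\t=2\pi(k+\d)/N,\qquad k\in\Z+\tfrac{n-1}2\pmod N.$$
We write a state $W$ as a pair $(I,\d)$, where $I$ is a set of $n$ indices $k$, and we allow $\d$ to be complex. Let $W_0=(I_0,0)$, where $I_0=\{k:\ |k|<n/2\}$. The function $\log v$ is analytic outside the lemniscate, and we define $\log\tau=N\log r+2\pi i\d-\sum_i\log v_i$. Since $\z=F(\z)v^{-\rho}$,
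\begin{equation}\label{mom}
\Pi=\tau^\rho\exp\Bigl(\frac{2\pi i}N\sum_{k\in I}k\Bigr).
\end{equation}

\begin{lem}\label{perron}
For $r>r_c$, $R_{W_0}$ and $L_{W_0}$ are constant multiples of positive functions.
\end{lem}
\begin{proof}
At the configuration $x_j=j$, $R_{W_0}$ is a non-zero multiple of a Vandermonde determinant, and we normalise it to be $1$ there. As $W_0$ is closed under conjugation, $R_{W_0}$ is then real and $\tau>0$. So $\tau^{-|x|/N}R_{W_0}(x)$ is a real eigenvector of an irreducible non-negative matrix on $C_n^N$, and it depends continuously on $r$. As $r\to\infty$ it tends to a multiple of $\prod_{i<j}\sin(\pi(x_j-x_i)/N)$, which is positive. A non-negative eigenvector of such a matrix is strictly positive, so positivity persists for all $r>r_c$. The same applies to $L_{W_0}$.
\end{proof}

Choose $r$ so that $\tau_0:=\tau(W_0)=q^N$. By (\ref{mom}), this is a Riemann sum approximation to (\ref{q}). Hence $r$, and the quantities $\g,K,\s,\O$ computed from $r$ and $\rho=n/N$, differ by $O(1/N)$ from those of the introduction. We use these values from now on. By Lemma~\ref{perron}, $P(x,y)=T(x,y)R_{W_0}(y)/(\Lambda_0R_{W_0}(x))$, where $\Lambda_0=\Lambda(W_0)$, and the stationary law is proportional to $L_{W_0}R_{W_0}$.

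For states $W=(I,\d)$ and $W'=(I',\d')$, with angles $\t_k$ and $\t'_l$, put $\eta=\d-\d'$ and
$$\cC(W,W')=\det\Biggl(\frac{2\sin\pi\eta}N\,\frac{\sqrt{\dot\z(\t_k)}\sqrt{\dot\z(\t'_l)}}{\z(\t_k)-\z(\t'_l)}\Biggr)_{k\in I,\,l\in I'},\qquad
V(W,W')=\frac{\tau/\tau'-1}{e^{2\pi i\eta}-1}\,\cC(W,W').$$
Here a dot denotes $d/d\t$, and we fix an analytic branch of $\sqrt{\dot\z}$. By Lemma~\ref{cauchy}, $V$ is analytic in $\d$ and $\d'$, even when $\eta\in\Z$. Define $s(W)$ by $2\pi is=\log\tau-\log\tau_0$, and note that $\g_N:=V(W_0,W_0)$ is the value of $ds/d\d$ at $W_0$.

Now fix $m\ge2$ points $(a_j,t_j)$ with $t_1<\cdots<t_m$. For $j<m$, let $\mathsf a_j=a_{j+1}-a_j$ and $\mathsf t_j=t_{j+1}-t_j$, and put
$$\bar b_j=\rho\,\mathsf a_j-(\rho+\s)\mathsf t_j,\qquad
w_j(W)=(\Lambda/\Lambda_0)^{\mathsf t_j}(\Pi/\Pi_0)^{-\mathsf a_j}(\tau/\tau_0)^{\bar b_j},$$
where $\Pi_0=\Pi(W_0)$.

\begin{prop}\label{law}
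For $b\in\Z^{m-1}$, the probability that $h(a_{j+1},t_{j+1})-h(a_j,t_j)=b_j$ for all $j<m$ is
\begin{equation}\label{pmf}
\frac1{\g_N}\sum_{I_1,\ldots,I_{m-1}}\int_{[-\frac12,\frac12]^{m-1}}\prod_{j=1}^mV(W_j,W_{j-1})\prod_{j=1}^{m-1}w_j(W_j)e^{2\pi is(W_j)(b_j-\bar b_j)}\,d\d_j,
\end{equation}
where $W_j=(I_j,\d_j)$ and $W_m=W_0$.
\end{prop}
\begin{proof}
Choose integers $B_j$ with $B_{j+1}-B_j=b_j$, and let $1_j$ denote multiplication by the indicator that the height at $a_j$ is $B_j$. The probability is
$$\frac{\langle L_{W_0},1_1T^{\mathsf t_1}1_2\cdots T^{\mathsf t_{m-1}}1_mR_{W_0}\rangle}{\Lambda_0^{t_m-t_1}\langle L_{W_0},1_1R_{W_0}\rangle}.$$
Expand each power of $T$ by Lemmas~\ref{eig} and~\ref{complete}. After translating and relabelling, $\langle L_{W'},1_jR_W\rangle$ is $(\Pi/\Pi')^{a_j}(\tau/\tau')^{-B_j}$ times the sum in Lemma~\ref{cauchy}. Share each weight $Q/Q'=\dot\z/(iN)$ equally between the two adjacent pairings. That sum then becomes $V(W,W')$ times $e^{i\pi n\eta}\prod_i(\z_i-p)/(\z'_i-p)$, and these last factors have product $1$ around the closed chain. In the same way the pairing in the denominator becomes $\g_N$.
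\end{proof}

\section{States of low energy}

Positive constants $c,C$ may depend on $\k$, $q$, $m$ and the limiting density, but not on $N$. Let $D$ be a fixed power of $\log N$ with $D\ge\log^2N$. We assume that
\begin{equation}\label{sep}
ND^{-1/3}\le\mathsf t_j\le CN,\qquad 1\le j<m.
\end{equation}
A quantity is called {\em negligible} if it is $O(N^{-A})$ for every $A$.

Put $g(\t)=\log(1-\z(\t))-\s\log v(\z(\t))$ and $\varepsilon=\Re g$. By (\ref{mom}), $|w_j|$ is the $\mathsf t_j$-th power of a multiple of $|\tau|^{-\s}\prod_{W^c}|1-\z|$, so $\varepsilon$ plays the role of a one-particle energy. It is an even function of $\t$. For $\k>1$ its two terms compete, and the following fact is what lets us treat the whole liquid phase.

\begin{lem}\label{mono}
We have $\dot\varepsilon>0$ on $(0,\pi)$, and $\dot g(\pi\rho)=i(\O+1)$. In particular $\Im\O<0$.
\end{lem}
\begin{proof}
With $\z_*=(1-\rho)p$ we have $\dot\z=i\z(\z-p)/(\z-\z_*)$, and $\Im\z>0$ on $(0,\pi)$. Therefore
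$$-i\dot g=\frac{\z(\z-p)}{(\z-\z_*)(\z-1)}-\frac{\s p}{\z-\z_*}
=1+\frac{1-p}{(1-\z_*)(\z-1)}+\Bigl(\frac{\rho(1-\rho)p^2}{1-\z_*}-\s p\Bigr)\frac1{\z-\z_*}.$$
This gives $\dot g(\pi\rho)$. If $p\le0$, the right side has negative imaginary part, so $\dot\varepsilon>0$.

Suppose that $p>0$, so that $\phi<\pi$. Then $U=\log|v|$ has $\dot U=p\Im\z/|\z-\z_*|^2>0$, and we may use it as a parameter. We have $|\z|=re^{-\rho U}$, $|\z-p|=re^{(1-\rho)U}$ and
$$p|1-\z|^2=|\z-p|^2-(1-p)|\z|^2+p(1-p).$$
Put $\s'=1-\rho-\s=(\vt_1-\vt_p)/\phi>0$. Differentiating,
$$p|1-\z|^2\frac{d\varepsilon}{dU}=\s'|\z-p|^2+(1-p)(\rho+\s)|\z|^2-\s p(1-p).$$
By the weighted arithmetic-geometric mean inequality, this is positive if $Y_1^\rho Y_2^{1-\rho}>1$, where
$$Y_1=\frac{\s'|\z-p|^2}{\rho\s p(1-p)},\qquad Y_2=\frac{(\rho+\s)|\z|^2}{(1-\rho)\s p}.$$
The product $Y_1^\rho Y_2^{1-\rho}$ does not depend on $\t$, so we may evaluate it at $\z=\o$. Let $S(x)=\sin(\phi x)/(\phi x)$. The law of sines, in the three triangles formed by $\o$ and two of the points $0,p,1$, gives
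$$Y_1=\frac{S(\rho)S(\s)}{S(1)S(\s')},\qquad Y_2=\frac{S(1-\rho)S(\s)}{S(1)S(\rho+\s)}.$$
On $[0,1]$ the function $S$ is positive, decreasing and log-concave, with $S(0)=1$. Hence $Y_2>1$. Also $S(\rho)S(\s)\ge S(\rho+\s)>S(1)$, so $Y_1>1$.
\end{proof}

Taking indices in $(-N/2,N/2]$, define the energy of $I$ by
$$E(I)=\sum_{k\in I\triangle I_0}\bigl||k|-n/2\bigr| .$$
For a pair of partitions $\l=(\mu,\nu)$, put $|\l|=|\mu|+|\nu|$. Let $I_\l$ be obtained from $I_0$ by raising its $i$th largest element by $\mu_i$ and lowering its $i$th smallest by $\nu_i$, for each $i$. The sets $I_\l+\ell$, with $|\l|\le D$ and $\ell\in\Z$, $|\ell|\le D$, are distinct. They have energy $|\l|+\ell^2$, and they include all sets of energy at most $D$. As $(I_\l+\ell,\d)$ and $(I_\l,\d+\ell)$ describe the same roots, we may absorb $\ell$ into $\d$. We write $(\l,\d)$ for $(I_\l,\d)$.

Let $|\l|,|\d|\le D$, and let $f$ be bounded and analytic in a fixed neighbourhood of $[-\pi\rho,\pi\rho]$. By Taylor's formula and the midpoint rule, the sum of $f$ over the angles of $(\l,\d)$, minus the same sum for $W_0$, is
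\begin{multline}\label{taylor}
\d\bigl(f(\pi\rho)-f(-\pi\rho)\bigr)\\
+\frac{2\pi}N\Bigl(\dot f(\pi\rho)\bigl(|\mu|+\tfrac12\d^2\bigr)-\dot f(-\pi\rho)\bigl(|\nu|+\tfrac12\d^2\bigr)\Bigr)+O(D^3/N^2).
\end{multline}
If instead $f$ is analytic near the complementary arc, then the sum over $W^c$ changes by minus this expression.

\begin{lem}\label{low}
Let $u_j=\exp(-2\pi i(\mathsf a_j+\O\mathsf t_j)/N)$. For $W=(\l,\d)$ with $|\l|,|\d|\le D$,
$$s(W)=\g\d+O(D^2/N),\qquad w_j(W)=u_j^{|\mu|}\,\bar u_j^{|\nu|}\,|u_j|^{\d^2}\bigl(1+O(D^3/N)\bigr).$$
\end{lem}
\begin{proof}
Apply (\ref{taylor}) to $\log v$. Since $\arg v(\o)=\pi-\phi$, this gives $s$. Next write
$$w_j=\mathrm{const}\cdot(\Lambda\Pi^{-1}\tau^{-\s})^{\mathsf t_j}(\Pi\tau^{-\rho})^{\mathsf t_j-\mathsf a_j}.$$
By (\ref{mom}), $\Pi\tau^{-\rho}=e^{2\pi i(|\mu|-|\nu|)/N}$. For the first factor, apply (\ref{taylor}) to $\log v$, and to $\log(1-\z)$ on the complementary arc. The term linear in $\d$ is $-2i\d(\vt_1-\pi+\s\phi)=0$. The next term is given by $\dot g(\pi\rho)=i(\O+1)$ and $\dot g(-\pi\rho)=i(\bar\O+1)$.
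\end{proof}

\begin{lem}\label{high}
If $|b_j-\bar b_j|\le\sqrt N$ for all $j$, then the terms of (\ref{pmf}) in which some $E(I_j)$ exceeds $D$ are negligible, even when summed and integrated in absolute value.
\end{lem}
\begin{proof}
The function $\z(\t)$ is analytic and injective modulo $2\pi$ near the real line. So, for a suitable choice of $l$ modulo $N$, the entries of $\cC$ are
$$\pm\frac{\sin\pi\eta}{\pi(k-l+\eta)}+O(1/N).$$
Suppose that $|\Im\eta|\le1/N$. Summed over $l\in\Z$, the squared moduli of the main terms give $1+O(1/N)$, by Parseval's identity. Each row therefore has norm at most $1+C(\log N)/N$, and Hadamard's inequality gives $|\cC|\le N^C$. Using the maximum principle on the discs of radius $1/N$ about integer values of $\eta$, we get $|V|\le N^C(1+|\tau/\tau'|)$ for real $\d,\d'$.

Let $|\d|\le\frac12$. Since $\log|v|$ is even and Lipschitz in $\t$, we have $\bigl|\log|\tau/\tau_0|\bigr|\le C(E(I)+1)/N$. By Lemma~\ref{mono}, $\varepsilon(\t)-\varepsilon(\pi\rho)$ has the sign of $|\t|-\pi\rho$ and modulus at least $c\bigl||\t|-\pi\rho\bigr|$. Comparing $(I,\d)$ with $(I_0,\d)$, for which $w_j=O(1)$, gives $|w_j|\le C\exp(-c\,\mathsf t_jE(I)/N)$.

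By (\ref{sep}), the integrand is thus at most $N^C\exp(-cD^{-1/3}\sum_jE(I_j))$. There are at most $e^{C\sqrt E}$ sets of energy at most $E$. So the terms in question contribute at most $N^C\exp(CD^{1/3}-cD^{2/3})$.
\end{proof}

\section{Cauchy determinants}

For states of low energy, we now compare $\cC$ with a determinant which does not depend on $\k$, namely
$$\cS(\l,\l';\eta)=\det\Bigl(\frac{\sin\pi\eta}{\pi(k-l+\eta)}\Bigr)_{k\in I_\l,\,l\in I_{\l'}}.$$
The {\em rank} of $\l$ is the cardinality of $I_\l\setminus I_0$. It is at most $\sqrt{2|\l|}$.

\begin{lem}\label{det}
Let $W=(\l,\d)$ and $W'=(\l',\d')$, where $|\l|,|\l'|\le D$, $|\d|,|\d'|\le D/2$ and $|\Im\d|,|\Im\d'|\le1$. Let $M,M'$ be the ranks of $\l,\l'$.
\begin{itemize}
\item[(i)] $\cC(W,W')=\cS(\l,\l';\eta)\exp(c_1\eta^2+O(D^3/N))$, where $c_1=O(1)$ does not depend on the states.
\item[(ii)] Suppose that $H\ge1+|\eta|$ and $2+H+|\l|+|\l'|\le d\le5D$. Then $|N^{\eta^2}V|$ and $|N^{\eta^2}\cS|$ are at most
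$$\cB(\l,\l')=\exp\Bigl\{CH(H+M+M')\log d-\frac{cM^2}{\log d}\,1_{M\ge C(H+M')\log^2d}\Bigr\}.$$
\end{itemize}
\end{lem}
\begin{proof}
(i) The function $\Psi(\t,\t')=\log\bigl((\z(\t)-\z(\t'))/(\t-\t')\bigr)$ is analytic near $[-\pi\rho,\pi\rho]^2$. Let $\mathsf m$ be the signed measure with mass $1$ at each angle of $W$ and $-1$ at each angle of $W'$. Cauchy's product formula, applied to both determinants, gives
$$\cC=\cS\exp\Bigl(\frac12\iint\Psi\,d\mathsf m\,d\mathsf m\Bigr).$$
Now apply (\ref{taylor}) in each variable.

(ii) By the maximum principle in $\d$, we may assume that $\eta$ is at distance at least $\frac14$ from $\Z$, provided we allow $|\Im\eta|\le3$. Then $|V|\le e^{CH^2}|\cS|$, so it is enough to bound $\cS$. Cauchy's formula and the product formula for the sine give
$$\cS(0,0;\eta)=\prod_{j\ge1}(1-\eta^2/j^2)^{\min(j,n)}.$$
Separating the factors with $j\le2d$, we find $|N^{\eta^2}\cS(0,0;\eta)|\le d^{CH^2}$.

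Let $A=I_\l\setminus I_0$, $B=I_0\setminus I_\l$ and $e=1_A-1_B$, and define $A',B',e'$ similarly. These sets lie within distance $d$ of the two ends $\pm n/2$. At each end, $e$ and $e'$ have sum zero. Cauchy's formula also gives
$$\Bigl|\frac{\cS(\l,\l';\eta)}{\cS(0,0;\eta)}\Bigr|=Y\prod_x\Gamma_\eta(x)^{e(x)}\prod_y\Gamma_{-\eta}(y)^{e'(y)},\qquad
\Gamma_\eta(x)=\frac{\prod_{l\in I_0\setminus\{x\}}|x-l|}{\prod_{l\in I_0}|x-l+\eta|},$$
where $Y$ is the modulus of the Cauchy determinant with rows $(A+\eta)\cup B'$ and columns $(B+\eta)\cup A'$.

Let $x$ be within distance $d$ of $\pm n/2$. The indices $l$ with $|x-l|>2d$ contribute $(n/d)^{\mp\Re\eta}e^{O(H)}$ to $\Gamma_\eta(x)$, and the others contribute $d^{O(H)}$. The powers of $n$ cancel at each end. Hence the two products are together at most $d^{CH(M+M')}$. The matrix defining $Y$ has size $M+M'\le d$ and entries of modulus at most $4$, so $Y\le d^{C(M+M')}$. This proves the bound without its negative term.

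To obtain that term, write $Z(A,B)=|\det(1/(a-b))_{a\in A,b\in B}|$, so that
$$Y=Z(A,B)\,Z(A',B')\prod_{x,y}|x-y+\eta|^{-e(x)e'(y)}.$$
Factors coming from pairs of points at opposite ends are $n(1+O(d/n))$, and they cancel up to a bounded factor. The last product is therefore at most $Cd^{CMM'}$. For the same reason $Z(A,B)$ is, up to a bounded factor, the product of the corresponding determinants at the two ends. Each of these has the form $|\det(1/(\alpha_i+\beta_j))|$ with $\alpha_i,\beta_j\in[\frac12,d]$. As $1/(\alpha+\beta)=\int_0^\infty e^{-\alpha t}e^{-\beta t}dt$, the Cauchy-Schwarz inequality bounds it by the geometric mean of
$$\det\Bigl(\frac1{\alpha_i+\alpha_j}\Bigr)=\prod_i\frac1{2\alpha_i}\prod_{i<j}\Bigl(\frac{\alpha_i-\alpha_j}{\alpha_i+\alpha_j}\Bigr)^2$$
and the same expression in $\beta$. Every factor here is at most $1$, and a pair lying in a common dyadic interval gives at most $\frac19$. There are $O(\log d)$ such intervals. Thus $Z(A',B')\le C$ and $Z(A,B)\le C\exp(CM-cM^2/\log d)$. If $M$ exceeds a large multiple of $M'\log^2d$, this decay absorbs the factor $d^{CMM'}$.
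\end{proof}

\begin{lem}\label{chain}
Take $d=5D$, $1\le H\le D$ and $\l_0=\l_m=0$. Then
$$\sum_{|\l_1|,\ldots,|\l_{m-1}|\le D}\ \prod_{j=1}^m\cB(\l_j,\l_{j-1})\le\exp\bigl(H^2(\log D)^C\bigr).$$
\end{lem}
\begin{proof}
Put $\mathsf L=\log d$. Let $M_j$ be the rank of $\l_j$, and let $M^*=M_{j^*}$ be the largest of these. Let $j_0$ be the last $j\le j^*$ for which the indicator in $\cB(\l_j,\l_{j-1})$ equals $1$, with $j_0=0$ if there is none. For $j_0<j\le j^*$ we have $H+M_j\le C\mathsf L^2(H+M_{j-1})$. Hence $M_{j_0}^2\ge\mathsf L^{-C}(M^*)^2-H^2$. At most $e^{C\mathsf LM^*}$ terms have a given value of $M^*$. So the sum is at most
$$\sum_{M^*\ge0}\exp\bigl\{CH(H+M^*)\mathsf L-\mathsf L^{-C}(M^*)^2\bigr\}\le\exp(H^2\mathsf L^{C'}).\qedhere$$
\end{proof}

Since $D$ is a power of $\log N$, this bound is $N^{o(H^2)}$.

\section{Convergence to the Gaussian free field}

Let $s\in\C^{m-1}$ satisfy $|s_j|\le D^{2/3}$ and $|\Im s_j|\le\g/2$, and put $s_0=s_m=0$. By Lemma~\ref{low}, for each $|\l_j|\le D$ the equation $s(\l_j,\d_j)=s_j$ has a unique solution with $|\d_j|\le D/2$. It is analytic in $s_j$, and
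\begin{equation}\label{inv}
\d_j=s_j/\g+O(D^2/N),\qquad d\d_j/ds_j=1/\g+O(D^2/N).
\end{equation}
With $W_j=(\l_j,\d_j)$, define the analytic function
$$\Phi(s)=\frac1{\g_N}\sum_{|\l_1|,\ldots,|\l_{m-1}|\le D}\ \prod_{j=1}^mV(W_j,W_{j-1})\prod_{j=1}^{m-1}w_j(W_j)\frac{d\d_j}{ds_j}.$$
By Lemmas~\ref{low}, \ref{det} and~\ref{chain}, the sum of the moduli of its terms is at most
\begin{equation}\label{Phi}
N^{-K\Re\sum_j(s_j-s_{j-1})^2+o(1+|s|^2)}.
\end{equation}
Let $\tilde h(a,t)=h(a,t)-\rho a+(\rho+\s)t$, which has period $N$ in $a$, and write $\tilde h_j=\tilde h(a_j,t_j)$.

\begin{prop}\label{char}
Assume (\ref{sep}). Then $\Phi(0)=1$ and, for real $s$ with $|s|\le\frac1{10}$,
$$\E\exp\Bigl(2\pi i\sum_{j=1}^m(s_j-s_{j-1})\tilde h_j\Bigr)=\Phi(s)+O(N^{-c}).$$
The same holds for each fixed partial derivative in $s$.
\end{prop}
\begin{proof}
Suppose that $|b_j-\bar b_j|\le\sqrt N$ for all $j$. By Lemma~\ref{high}, we may replace the sum and integral in (\ref{pmf}) by a sum over $|\l_j|\le D$ and an integral over $|\d_j|\le D^{2/3}/(2\g)$. Move each contour by $O(D^2/N)$ so that $s_j$ becomes real. The factor $e^{2\pi is_j(b_j-\bar b_j)}$ stays bounded as we do so. By the bounds which gave (\ref{Phi}), the region where some $|s_j|\ge D^{2/3}/4$ is negligible, and this region includes the ends of the contours. Hence, up to a negligible error, the probability in Proposition~\ref{law} is
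\begin{equation}\label{ft}
\int_{\R^{m-1}}\chi(s)\Phi(s)e^{2\pi is\cdot(b-\bar b)}ds .
\end{equation}
Here $\chi$ is a smooth cutoff, equal to $1$ when all $|s_j|\le D^{2/3}/4$ and vanishing when some $|s_j|\ge D^{2/3}/2$.

By Cauchy's estimates, each derivative of $\chi\Phi$ is $O(N^C)$, with $C$ independent of the order. So (\ref{ft}) is negligible when summed, with any polynomial weight, over the remaining $b$. Let $\mathcal E$ be the event that $|\tilde h_{j+1}-\tilde h_j|\le\sqrt N$ for all $j$. Poisson summation now gives
\begin{equation}\label{poisson}
\E\Bigl[1_{\mathcal E}\exp\Bigl(-2\pi i\sum_{j<m}s_j(\tilde h_{j+1}-\tilde h_j)\Bigr)\Bigr]=\sum_{\ell\in\Z^{m-1}}e^{-2\pi i\ell\cdot\bar b}(\chi\Phi)(s+\ell),
\end{equation}
up to a negligible error, and likewise for derivatives.

We claim that $\Phi(\ell)=1_{\ell=0}$ for integer $\ell$. At such a point every $\tau(W_j)$ equals $\tau_0$. If $\eta\notin\Z$, the numerator $\tau/\tau'-1$ makes $V(W,W')$ vanish. If $\eta\in\Z$, the ratio in the definition of $V$ stays bounded, while $\cC(W,W')=0$ unless the two sets of roots coincide. So only the term with every $W_j=W_0$ survives, and it equals $\g_N^{-1}\g_N^m\g_N^{-(m-1)}=1$.

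Taking $s=0$ in (\ref{poisson}) shows that $1-\P(\mathcal E)$ is negligible. The differences of $\tilde h$ are deterministically $O(N)$, so we may remove the indicator. Finally, by (\ref{Phi}) and Cauchy's estimates on discs of radius $1/\log N$, the terms with $\ell\ne0$ and their derivatives sum to $O(N^{-c})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{var}]
Take $m=2$ and $\epsilon N\le\mathsf t_1\le N/\epsilon$, and let $s$ lie in a small fixed complex disc about $0$. Apply Lemma~\ref{det}(ii) with $H=2$ and $d=4+|\l|$. By Lemma~\ref{low}, $|w_1|\le Ce^{-c|\l|}$. Therefore
$$|N^{2Ks^2}\Phi(s)|\le C\sum_\l\exp\bigl(C\sqrt{|\l|}\log(4+|\l|)-c|\l|\bigr)\le C .$$
Thus $\Phi(s)$ is $N^{-2Ks^2}$ times a bounded analytic function which equals $1$ at $s=0$. By Proposition~\ref{char}, $\tilde h_2-\tilde h_1$ has mean $O(1)$ and variance $\pi^{-2}K\log N+O(1)$. Taking $s$ of order $(\log N)^{-1/2}$ gives asymptotic normality.
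\end{proof}

The same argument bounds the higher moments. Any two points whose times differ by $O(N)$ can be compared through a third, at a time distance of order $N$ from both. So for all such points $P,P'$ and each $k$,
\begin{equation}\label{apriori}
\E|\tilde h(P)-\tilde h(P')|^k\le C_k(\log N)^{k/2}.
\end{equation}

\begin{prop}\label{wick}
Let $P_1,P_1',\ldots,P_k,P'_k$ be points whose times, when put in order, satisfy (\ref{sep}). Then
$$\E\prod_{i=1}^k\bigl(\tilde h(P_i)-\tilde h(P'_i)\bigr)=\sum\prod_{\{i,j\}}G_{ij}+O(N^{-c}),$$
where the sum is over pairings of $\{1,\ldots,k\}$ and
$$G_{ij}=G\Bigl(\frac{P_i-P_j}N\Bigr)-G\Bigl(\frac{P_i-P'_j}N\Bigr)-G\Bigl(\frac{P'_i-P_j}N\Bigr)+G\Bigl(\frac{P'_i-P'_j}N\Bigr).$$
\end{prop}
\begin{proof}
List the $m=2k$ points in order of time. Put $\alpha_j=y_i$ if the $j$th point is $P_i$, and $\alpha_j=-y_i$ if it is $P'_i$. Define $s$ by $2\pi i(s_j-s_{j-1})=\alpha_j$, and let $\hat\eta_j=\alpha_j/(2\pi i\g)$. By Proposition~\ref{char}, the required moment is the coefficient of $y_1\cdots y_k$ in $\Phi$, up to $O(N^{-c})$.

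We compute this coefficient by Cauchy's formula on the torus $|y_i|=1/\log N$. By (\ref{inv}), $\d_j-\d_{j-1}=\hat\eta_j+O(D^2/N)$ there. Insert Lemma~\ref{low} and Lemma~\ref{det}(i), and replace $\d_j-\d_{j-1}$ by $\hat\eta_j$. Lemma~\ref{det}(ii) and Cauchy's estimate control the resulting change in $\cS$, and Lemma~\ref{chain} allows us to sum the errors. Up to $O(N^{-1+o(1)})$, we obtain
\begin{equation}\label{main}
\Phi=\Theta\prod_{j=1}^{m-1}|u_j|^{Ks_j^2}\sum_{\l_1,\ldots,\l_{m-1}}\prod_{j=1}^m\cS(\l_j,\l_{j-1};\hat\eta_j)\prod_{j=1}^{m-1}u_j^{|\mu_j|}\bar u_j^{|\nu_j|},
\end{equation}
where
$$\Theta=\prod_{j=1}^m\frac{e^{\alpha_j}-1}{\g(e^{\alpha_j/\g}-1)}\,e^{c_1\hat\eta_j^2}.$$
The factor $\Theta$ is even in each $y_i$ and equals $1$ at the origin, so it does not affect our coefficient.

Only the terms of order at most one in each $\hat\eta_j$ matter. We have
$$\cS(\l,\l';\eta)=1_{\l=\l'}+\eta\,\cD(\l,\l')+O(\eta^2),$$
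where $\cD$ moves one index by some $l\ne0$, with weight $1/l$ and the sign of the resulting permutation. Identify $\l=(\mu,\nu)$ with the tensor product of the Schur functions indexed by $\mu$ and $\nu$. Let $J_l$ be multiplication by the $l$th power sum, so that $J_l$ raises degrees by $l$ and $[J_l^*,J_{l'}]=l\,1_{l=l'}$. For $|\l|,|\l'|\le D$, the Murnaghan-Nakayama rule~\cite[I.3, Example 11]{mac} says that $\cD(\l,\l')$ is the matrix element of
$$\sum_{l\ge1}\frac1l\bigl((J_l-J_l^*)\otimes1-1\otimes(J_l-J_l^*)\bigr).$$
In the basis of power sums, a product of at most $m$ such operators creates at most $m$ parts, and the weights are polynomially bounded. Since $|u_j|\le\exp(-cD^{-1/3})$, removing the restriction $|\l_j|\le D$ makes a negligible difference.

Wick's theorem now applies. With $u_{ij}=u_i\cdots u_{j-1}$, the contraction between the operators at points $i<j$ is
$$-\sum_{l\ge1}\frac{u_{ij}^l+\bar u_{ij}^l}l=\log|1-u_{ij}|^2 .$$
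So, up to a negligible error, the sum in (\ref{main}) has the same square-free coefficients as $\prod_{i<j}|1-u_{ij}|^{2\hat\eta_i\hat\eta_j}$. Since $\sum_j\hat\eta_j=0$, we also have
$$\prod_j|u_j|^{Ks_j^2}=\prod_{i<j}|u_{ij}|^{-\hat\eta_i\hat\eta_j}.$$
Finally,
$$\hat\eta_i\hat\eta_j\log\frac{|1-u_{ij}|^2}{|u_{ij}|}=\alpha_i\alpha_j\,G\Bigl(\frac{a_j-a_i}N,\frac{t_j-t_i}N\Bigr).$$
The coefficient of $y_1\cdots y_k$ in the exponential of the sum of these terms is the stated sum over pairings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gff}]
Let $\tilde X_N$ be defined like $X_N$, with $\tilde h$ in place of $h$. The two differ by a deterministic constant. We may assume that the positive and negative parts $\varphi^\pm$ of $\varphi$ each have integral $1$. Then
$$\tilde X_N=\iint\varphi^+(u)\varphi^-(u')\bigl(\tilde h(\lfloor Nu\rfloor)-\tilde h(\lfloor Nu'\rfloor)\bigr)\,du\,du'.$$
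So $\E\tilde X_N^k$ is an integral, over $2k$ points, of the moments in Proposition~\ref{wick}. Take $D=(\log N)^{3k+3}$. The set on which (\ref{sep}) fails has measure $O(D^{-1/3})$, so by (\ref{apriori}) it contributes $o(1)$. Elsewhere Proposition~\ref{wick} applies, and rounding the points and the parameters changes $G$ by $O(N^{-1+o(1)})$. The function $G$ has only a logarithmic singularity. Hence $\E\tilde X_N^k$ converges to the $k$th moment of the Gaussian law in the theorem. In particular $\E\tilde X_N\to0$, and the result follows.
\end{proof}

We close by noting two limits of the method. For $\k<1$, the range $q\le q_c$ is not covered: there the roots lie on a singular or disconnected curve, and Sections 3 and~4 would have to be modified. Also, our estimates reach distances of order $N/(\log N)^A$, for any $A$, but not bounded distances. They therefore do not give the corresponding theorem for the Gibbs measures on the whole plane.

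\begin{thebibliography}{99}

\bibitem{bl1} J. Baik and Z. Liu, Fluctuations of TASEP on a ring in relaxation time scale. {\em Comm. Pure Appl. Math.} 71 (2018), 747--813.

\bibitem{bl2} J. Baik and Z. Liu, Multipoint distribution of periodic TASEP. {\em J. Amer. Math. Soc.} 32 (2019), 609--674.

\bibitem{dklm} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. Preprint, 2026.

\bibitem{dkw} J. de Gier, R. Kenyon and S. S. Watson, Limit shapes for the asymmetric five vertex model. {\em Comm. Math. Phys.} 385 (2021), 793--836.

\bibitem{gmt} A. Giuliani, V. Mastropietro and F. L. Toninelli, Non-integrable dimers: universal fluctuations of tilted height profiles. {\em Comm. Math. Phys.} 377 (2020), 1883--1959.

\bibitem{gs} L.-H. Gwa and H. Spohn, Bethe solution for the dynamical-scaling exponent of the noisy Burgers equation. {\em Phys. Rev. A} 46 (1992), 844--854.

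\bibitem{huang} J. Huang, Height fluctuation for lozenge tilings of polygons. arXiv:2609.04789.

\bibitem{ks} D. Karevski and G. M. Sch\"utz, Conformal invariance in driven diffusive systems at high currents. {\em Phys. Rev. Lett.} 118 (2017), 030601.

\bibitem{kenyon} R. Kenyon, Dominos and the Gaussian free field. {\em Ann. Probab.} 29 (2001), 1128--1137.

\bibitem{kp} R. Kenyon and I. Prause, Gradient variational problems in $\R^2$. {\em Duke Math. J.} 171 (2022), 3003--3022.

\bibitem{kkmst} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras, A form factor approach to the asymptotic behavior of correlation functions in critical models. {\em J. Stat. Mech.} (2011), P12010.

\bibitem{mac} I. G. Macdonald, {\em Symmetric Functions and Hall Polynomials}, second edition. Oxford University Press, 1995.

\bibitem{mow} A. P. Metcalfe, N. O'Connell and J. Warren, Interlaced processes on the circle. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 45 (2009), 1165--1184.

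\bibitem{ms} K. Motegi and K. Sakai, Vertex models, TASEP and Grothendieck polynomials. {\em J. Phys. A} 46 (2013), 355201.

\bibitem{nk} J. D. Noh and D. Kim, Interacting domain walls and the five-vertex model. {\em Phys. Rev. E} 49 (1994), 1943--1961.

\bibitem{spohn} H. Spohn, Bosonization, vicinal surfaces, and hydrodynamic fluctuation theory. {\em Phys. Rev. E} 60 (1999), 6411--6420.

\end{thebibliography}

\end{document}
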